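\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

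\title[Refined similarity in isotropic Gaussian turbulence]{Refined similarity and small-scale universality in isotropic Gaussian turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kolmogorov's 1962 hypothesis of refined similarity for a passive scalar in the incompressible Kraichnan model at zero diffusivity, in every dimension $d\ge3$ and for every H\"older exponent $\alpha\in(0,1)$ of the velocity. We first show that the anomalous dissipation exists at each fixed time and is given by a pathwise Yaglom formula. Let $\eps_r$ be its local average at scale $r$. For non-degenerate initial data, the scalar increments divided by $r^{1-\alpha}\sqrt{\eps_r}$ converge in law as $r\to0$ and become independent of $\eps_r$. The limit depends neither on the datum nor on the large scales of the velocity. It is isotropic, and it is homogeneous and scale invariant up to normalization. In particular Kolmogorov's multipliers are universal and decouple at distant scales. The proof is not perturbative. It treats zooming in at a point as a product of independent random compact operators, and shows that the leading Lyapunov exponent of this product is finite and simple.
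\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this work is a passive scalar $\theta$ on $\R^d$ solving the stochastic transport equation
\begin{equation}\label{STE}\tag{STE}
\dd\theta+\circ\dd W\cdot\nabla\theta=0 .
\end{equation}
The velocity is a centred Gaussian field with $\EE[W_t(x)\otimes W_s(x')]=(t\wedge s)C(x-x')$, where
\[
C(x)=\int_{\R^d}e^{ik\cdot x}E(k)P_k^\perp\dd k,\qquad P_k^\perp=I-\frac{k\otimes k}{|k|^2}.
\]
It is thus homogeneous and divergence-free. The following is in force throughout.

\begin{assumption}\label{ass}
We have $d\ge3$ and $\alpha\in(0,1)$. The spectrum $E$ is radial, positive and bounded, and $E(k)=|k|^{-d-2\alpha}(1+O(|k|^{-\sigma}))$ as $|k|\to\infty$, for some $\sigma>0$. We put $\zeta:=2-2\alpha$.
\end{assumption}

The main example is the Kraichnan model \cite{Kr68}, with $E(k)=(m^2+|k|^2)^{-d/2-\alpha}$. Le Jan and Raimond \cite{LJR02} showed that \eqref{STE} has a unique solution adapted to $W$, and this solution is the limit of vanishing diffusivity. Its second-order statistics are now well understood \cite{Ro24,GGM26,DGP25}. In particular Drivas, Galeati and Pappalettera \cite{DGP25} constructed the space-time measure $\mathcal D[\theta]$ that describes the anomalous loss of $\theta^2$. They proved Yaglom's law in expectation: the mean square increment at distance $r$ is asymptotically a constant times $r^{\zeta}\,\EE\mathcal D[\theta]$.

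The statistical theory of turbulence asks for the whole law of the increments. Its basic claim is that this law forgets how the fluid is stirred. Since the dissipation fluctuates strongly, Kolmogorov and Obukhov \cite{Ko62,Ob62} proposed to measure increments in units of its \emph{local} average $\eps_r$ at scale $r$; see \cite{SKS95} for scalars. In the present model their \emph{refined similarity hypothesis} reads
\begin{equation}\label{RSH}
\theta(x+ry)-\theta(x)\approx V(y)\,r^{1-\alpha}\sqrt{\eps_r},\qquad r\ll1,
\end{equation}
where $V$ has a universal law and is independent of $\eps_r$. Kolmogorov also postulated that ratios of increments, now called multipliers, are universal and become independent at widely separated scales; see \cite{CCES03}. Mailybaev \cite{Ma22} has recast these statements as the restoration of a hidden scale invariance, which acts on fields modulo their amplitude.

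The physics literature computes anomalous exponents of the Kraichnan model by perturbation theory \cite{GK95,CFKL95} and by simulation \cite{LCT26}. Multipliers and hidden symmetry have been analysed in shell models of advection \cite{TM24,MT26}. Recent rigorous work on \eqref{STE} and on other kinematic models concerns anomalous dissipation, regularity, dispersion and Yaglom's law; see \cite{Dr26,FM26}. We know of no earlier proof of \eqref{RSH}, or of the existence of a universal small-scale limit, for a scalar in a rough flow. We give one here.

\subsection{Main results}
We call $\theta_0$ \emph{tempered} if $\theta_0\in L^2((1+|x|)^{-N}\dd x)$ for some $N$. We call it \emph{non-degenerate} if it is smooth, it grows at most polynomially together with its first two derivatives, and the set $\{\nabla\theta_0\ne0\}$ is connected and of full measure. The last condition holds whenever the critical points are isolated. An example is $\theta_0(x)=x_1$, the standard experiment with an imposed mean gradient.

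The first task is to give a meaning to $\eps_r$, since $\mathcal D[\theta]$ is only a measure in space-time. Let
\[
Q_0(y)=\int(1-\cos k\cdot y)\,|k|^{-d-2\alpha}P^\perp_k\dd k,
\]
and define $c_0$ by $Q_0(y)y=c_0|y|^{2\alpha}y$. Richardson's probability density
\[
p_\tau(y)=\mathrm{const}\cdot\tau^{-d/\zeta}\exp\big(-|y|^\zeta/(c_0\zeta^2\tau)\big)
\]
solves $\partial_\tau p_\tau=Q_0:D^2p_\tau$, cf.\ \cite{EX00}. With $\delta_yf=f(\cdot+y)-f$, set
\begin{equation}\label{epsdef}
\eps[f]:=\lim_{\tau\to0}\frac1{2\tau}\Big(\int p_\tau(y)|\delta_yf(x)|^2\dd y\Big)\dd x
\end{equation}
whenever the limit exists in the space $\mathcal M$ of non-negative Radon measures with the vague topology.

\begin{theorem}\label{thm:diss}
Let $\theta_0$ be tempered and $t>0$. Then $\eps[\theta_t]$ exists almost surely. If $\theta_0\in L^2$, then almost surely $\mathcal D[\theta](\mathrm dt,\mathrm dx)=\eps[\theta_t](\mathrm dx)\dd t$ on $(0,\infty)\times\R^d$.
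\end{theorem}

This is a pathwise and instantaneous form of \cite[Theorem 1.2]{DGP25}. Now fix a smooth radial probability density $\chi$ supported in the unit ball, with $\chi(0)>0$. Given $t>0$ and $x\in\R^d$, define
\[
\eps_r:=r^{-d}\int\chi\Big(\frac{x'-x}r\Big)\,\eps[\theta_t](\mathrm dx'),\qquad
V_r(y):=\frac{\theta_t(x+ry)-\theta_t(x)}{r^{1-\alpha}\sqrt{\eps_r}},
\]
with $V_r:=0$ and $\log\eps_r:=0$ if $\eps_r=0$. Equivalently, $V_r=\cN(\theta_t(x+r\,\cdot))$, where
\[
\cN(f):=\big(f-f(0)\big)\big/\la\eps[f],\chi\ra^{1/2}.
\]
We regard $\bV_r:=(V_r,\eps[V_r])$ as an element of $L^2(\mathfrak m)\times\mathcal M$, for an arbitrary finite measure $\mathfrak m$ with compact support. Convergence in law for all such $\mathfrak m$ covers both $L^2_{loc}$ and finite-dimensional distributions. It also covers the multipliers $\eps_{\rho r}/\eps_r$. Our main result is the following.

\begin{theorem}[Refined similarity]\label{thm:main}
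There is a random field $V$, whose law depends only on $d$, $\alpha$ and $\chi$, with the following properties. Put $\bV=(V,\eps[V])$. Let $E$ satisfy Assumption \ref{ass}, let $\theta_0$ be non-degenerate, and let $t>0$, $x\in\R^d$.
\begin{enumerate}
\item Almost surely $\eps_r>0$ for all small $r$, and $\bV_r\to\bV$ in law as $r\to0$.
\item For every bounded continuous $\Psi$ and every event $A\in\sigma(W_s:s\le t)$,
\[
\lim_{r\to0}\ \sup_g\ \Big|\EE\big[\mathbf 1_A\,g(\log\eps_r)\,\Psi(\bV_r)\big]-\EE\big[\mathbf 1_A\,g(\log\eps_r)\big]\,\EE\Psi(\bV)\Big|=0,
\]
where $g$ ranges over all $1$-Lipschitz functions from $\R$ to $[-1,1]$.
\item If $r_1\to0$ and $r_{i+1}/r_i\to0$ for $i<k$, then $(\bV_{r_1},\dots,\bV_{r_k})$ converges in law to $k$ independent copies of $\bV$.
\item For all $y_0\in\R^d$, $\rho>0$ and $R\in O(d)$, both fields $\pm\cN(V(y_0+\rho R\,\cdot))$ have the law of $V$.
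\end{enumerate}
\end{theorem}

Parts (1) and (2) are \eqref{RSH}. Part (2) says that knowing $\eps_r$ to any fixed relative precision, together with any fixed event, gives no information on $V_r$ in the limit. Part (3) is Kolmogorov's hypothesis on distant scales. Part (4) is the hidden symmetry. It includes the return to isotropy, which holds even under a mean gradient.

Behind Theorem \ref{thm:main} is an almost sure statement: near a typical point, all scalars in the same flow agree to leading order up to an affine map.

\begin{theorem}\label{thm:align}
There is $h=h(d,\alpha)\in(1-\alpha,1]$ with the following property. Let $\theta,\theta'$ solve \eqref{STE} with the same $W$, with $\theta_0$ non-degenerate and $\theta_0'$ tempered. Fix $t>0$ and $x\in\R^d$. Then almost surely, as $r\to0$,
\[
\fint_{|y|<r}|\delta_y\theta_t(x)|^2\dd y=r^{2h+o(1)},\qquad \eps_r=r^{2h-\zeta+o(1)},
\]
and, for a random variable $\varkappa$ and a deterministic $\gamma>0$,
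\[
\fint_{|y|<r}|\delta_y\theta'_t(x)-\varkappa\,\delta_y\theta_t(x)|^2\dd y=O(r^{2h+\gamma}).
\]
The measure $\eps[\theta_t']$ is almost surely singular with respect to Lebesgue measure. Moreover $\sup_{m\in\R}\PP(|\log\eps_r-m|\le L)\to0$ for every $L$.
\end{theorem}

By the last assertion the random normalization in \eqref{RSH} is necessary: no deterministic one gives a non-trivial limit.

Let us describe the proof. We move with a fluid particle that ends at $(t,x)$. The scalar at scale $\lambda^{-n}$, one turnover time before $t$, determines the scalar at scale $\lambda^{-n-1}$ through a random linear operator. These operators are independent because $W$ is white in time. They are compact because the equation regularizes, and they approach a stationary sequence exponentially fast. We let them act on functions modulo constants and prove three facts.

First, the leading Lyapunov exponent is finite. The dipole moment of a mean-zero solution is a martingale, and incompressibility forces it to fluctuate in at least $d-1$ directions. For $d\ge3$ it therefore cannot tend to zero. Second, this exponent is simple. Otherwise Ledrappier's invariance principle \cite{Le86} gives a rigid identity, which we contradict by stirring the fluid until the operator has nearly rank one. Hence the scalar is locally a multiple of one profile. Third, the same stirring can change the multiple by any factor, and this makes it asymptotically independent of the profile.

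The moving frame goes back to Belinicher and L'vov \cite{BL87}. The role of rank-one limits is classical for random matrices \cite{GR85}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS22} combined an invariance principle with controllability to prove Lagrangian chaos.

\begin{remark}[On the initial datum]\label{rem:data}
For any tempered datum $\theta_0'$, the proof gives parts (1)--(3) of Theorem \ref{thm:main} conditionally on $\{\varkappa\ne0\}$. The map $\theta_0'\mapsto\varkappa$ is almost surely a non-zero bounded linear functional on $L^2$. By Fubini's theorem, at given $(t,x)$ these statements hold unconditionally for almost every datum under any Gaussian measure of full support on $L^2$.
\end{remark}

\begin{remark}[What is not proved]
Theorem \ref{thm:main} concerns convergence in law. It does not give the relation between high moments of increments and of $\eps_r$, which are governed by rare events. Nor does it give lognormality of $\eps_r$. The restriction $d\ge3$ comes from Lemma \ref{lem:dipole}, and the planar case remains open.
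\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prelim} introduces the moving frame and the zoom operators. Section \ref{sec:diss} proves Theorem \ref{thm:diss}. Section \ref{sec:simple} treats the leading exponent, and Section \ref{sec:ampl} the amplitude. Theorems \ref{thm:main} and \ref{thm:align} are proved in Section \ref{sec:rsh}. Appendix \ref{app} contains the proofs of the kernel estimates of Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We may assume $\sigma<\zeta$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and we use the weight
\[
w(y):=\exp\big((1+|y|^2)^{(1-\alpha)/2}\big).
\]
The letter $c$ denotes a small positive exponent that may change from line to line.

If $\theta$ solves \eqref{STE}, then $\theta_{r^\zeta t}(ry)$ solves it with the spectrum $E_r(k)=r^{-d-2\alpha}E(k/r)$, which again satisfies Assumption \ref{ass}. Put $E_0(k)=|k|^{-d-2\alpha}$ and $Q_r(y)=\int(1-\cos k\cdot y)E_rP_k^\perp\dd k$. We have $E_r\lesssim E_0$ and $|E_r-E_0|\lesssim r^\sigma|k|^{-\sigma}E_0$. Hence, for $r\in[0,1]$,
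\begin{equation}\label{Q}
1\wedge|y|^{2\alpha}\lesssim Q_r(y)\lesssim|y|^{2\alpha},\qquad|Q_r(y)-Q_0(y)|\lesssim r^\sigma|y|^{2\alpha+\sigma}.
\end{equation}
Implicit constants never depend on $r\in[0,1]$.

\subsection{Eulerian kernels}
We recall some facts from \cite{LJR02} and \cite[Sections 2 and 6.3]{DGP25}, for a noise with spectrum $E_r$, $r>0$. The solution started from a Dirac mass at $x$ at time $s$ has, at time $t>s$, a density $\sK_{s,t}(x,\cdot)\in L^2$. For a kernel $K$ we write $\nu K=\int\nu(\mathrm dx)K(x,\cdot)$ and $Ku=\int K(\cdot,y)u(y)\dd y$. The solution with datum $\nu$ is $\nu\sK_{s,t}$, and this formula also defines it for tempered data.

The kernels are doubly stochastic, covariant under translations, and measurable with respect to the increments of the noise on $[s,t]$. They satisfy the Chapman--Kolmogorov equation. Transposing them amounts to reversing time. So if $\check\sK$ denotes the kernels of $\check W_s=W_{t-s}-W_t$, then
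\begin{equation}\label{repr}
\theta_t=\check\sK_{0,s}\,\theta_{t-s},\qquad0<s\le t .
\end{equation}
This defines $\theta_t(x)$ almost surely at each given $x$. By Jensen's inequality, tempered data stay tempered.

\begin{lemma}\label{lem:nash}
For $r\in(0,1]$, $t>0$ and $x,y\in\R^d$,
\begin{gather*}
\EE\|\sK_{0,t}(x,\cdot)\|_2^2\lesssim(1\wedge t)^{-d/\zeta},\\
\EE\|\delta_y\sK_{0,t}(x,\cdot)\|_2^2+\EE\|\sK_{0,t}(x+y,\cdot)-\sK_{0,t}(x,\cdot)\|_2^2\lesssim|y|^\zeta(1\wedge t)^{-1-d/\zeta}.
\end{gather*}
\end{lemma}

\subsection{The moving frame}\label{ssec:frame}
We build all the noises from one $\R^d$-valued white noise $\xi$ on $(0,\infty)\times\R^d$. Take an orthonormal basis of $L^2(\R^d;\R^d)$ with Fourier transforms in $C_c^\infty(\R^d\setminus\{0\})$, and let $B^j$ be the corresponding Brownian coordinates of $\xi$. Let $\sigma_j^r$ be the image of the $j$-th basis vector under the multiplier $((2\pi)^dE_r)^{1/2}P_k^\perp$. For $r>0$ put
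\[
X_t=\sum_j\sigma_j^r(0)B_t^j,\qquad W^r_t(y)=\sum_j\int_0^t\sigma^r_j(y-X_s)\dd B^j_s .
\]
By L\'evy's characterization $W^r$ is a noise with spectrum $E_r$, and $X$ is a particle carried by it. With $\sK$ the kernels of $W^r$, define
\[
K^r_{s,t}(x,y):=\sK_{s,t}(X_s+x,X_t+y).
\]
Let $v_j=\sigma_j^r-\sigma_j^r(0)$, so that $\sum_jv_j\otimes v_j=2Q_r$. Testing the equation with $\phi(\cdot-X_t)$ shows that $\nu_t=\nu K^r_{s,t}$ satisfies
\begin{equation}\label{weak}
\dd\la\nu_t,\phi\ra=\sum_j\la\nu_t,v_j\cdot\nabla\phi\ra\dd B_t^j+\la\nu_t,Q_r:D^2\phi\ra\dd t
\end{equation}
for finite measures $\nu$ and $\phi\in C_c^\infty$. The large-scale sweeping has disappeared, and \eqref{weak} makes sense for $r=0$. Let $\sS_\rho\xi(t,y)=\rho^{(d+\zeta)/2}\xi(\rho^\zeta t,\rho y)$, which is again a white noise. Then
\begin{equation}\label{scaling}
\rho^dK^r_{\rho^\zeta s,\rho^\zeta t}(\rho x,\rho y)=K^{r\rho}_{s,t}(x,y)\circ\sS_\rho .
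\end{equation}

\begin{prop}\label{prop:kernels}
There are doubly stochastic kernels $K^0_{s,t}$, measurable with respect to $\xi$ on $[s,t]$, which satisfy the Chapman--Kolmogorov equation, \eqref{weak} and \eqref{scaling}. The bounds of Lemma \ref{lem:nash} hold for $K^r$, $r\in[0,1]$. For $p>0$ and $t$ in compact subsets of $(0,\infty)$,
\begin{gather}
\EE\,K^r_{0,t}w^p\lesssim w^p,\qquad\EE\|\nu K^r_{0,t}\|^2_{L^2(w^p)}\lesssim\|\nu\|^2_{L^2(w^p)},\label{moment}\\
\EE\|K^r_{0,t}(x,\cdot)\|^2_{L^2(w^p)}\lesssim w(x)^{2p+1},\label{weighted}\\
\EE\|K^r_{0,t}(x,\cdot)-K^0_{0,t}(x,\cdot)\|^2_{L^2(w)}\lesssim r^c\,w(x)^3 .\label{stab}
\end{gather}
The bounds \eqref{moment} are uniform down to $t=0$. The kernel $K^r_{0,t}$ has the same law as its transpose.
\end{prop}

By \eqref{moment}, equation \eqref{weak} extends to growing test functions when $\nu$ has enough moments. We use this without comment.

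\subsection{The zoom operators}
Fix $\lambda$ by $\lambda^{1-\alpha}=10d$, and put $\sS=\sS_{1/\lambda}$. For $n\in\mathbb Z$ let $\xi_n$ be the restriction of $\sS^n\xi$ to the times $[\lambda^{-\zeta},1]$. The $\xi_n$ are independent and identically distributed, and $\sS$ is their shift. Large $n$ corresponds to small scales. We use the Hilbert space and its dual
\[
H=L^2(w^{-1})/\{\text{constants}\},\qquad H^*=\Big\{\nu\in L^2(w):\int\nu=0\Big\}.
\]
Define $T^ru=(K^r_{\lambda^{-\zeta},1}u)(\cdot/\lambda)$. This operator depends only on $\xi_0$ and preserves constants, so it acts on $H$. The function $w(x/\lambda)^5/w(x)$ is integrable. So \eqref{weighted} and \eqref{stab} give the Hilbert--Schmidt bounds
\begin{equation}\label{HS}
\EE\|T^r\|_{HS}^2+\EE\|(T^r)^*\|^2_{H^*\to L^2(w^2)}\lesssim1,\qquad\EE\|T^r-T^0\|^2_{HS}\lesssim r^c .
\end{equation}
By \eqref{scaling},
\begin{equation}\label{zoom}
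(K^r_{0,1}u)(\cdot/\lambda)=(K^{r/\lambda}_{0,1}\circ\sS)\,T^ru .
\end{equation}
Finally we set $T_n:=T^0\circ\sS^n$ and $T^{(n)}:=T_{n-1}\cdots T_0$.

A positive random variable $Z$ is called \emph{slowly varying} if $n^{-1}\log Z\circ\sS^n\to0$ almost surely. This holds as soon as the positive or the negative part of $\log Z\circ\sS-\log Z$ is integrable. Indeed, Birkhoff's theorem then gives an almost sure limit, and the limit in probability is zero.

\section{The dissipation measure at a fixed time}\label{sec:diss}

In this section we construct $\eps$ as a quadratic form on $H$, with bounds uniform in $r$. We use the Duchon--Robert flux \cite{DR00,DGP25} associated with the mollifier $p_\tau$,
\[
\Pi_\tau(f,\phi):=\frac12\iint\phi(x)\,\partial_\tau p_\tau(y)\,|\delta_yf(x)|^2\dd x\dd y .
\]

\begin{prop}\label{prop:form}
Let $r\in[0,1]$. Almost surely, $\eps[K^r_{0,1}u]$ exists for all $u\in H$. For $\phi\in C_c^\infty$, the map $\cE^r_\phi(u):=\la\eps[K^r_{0,1}u],\phi\ra$ is a bounded quadratic form on $H$, and for $\tau\le1$
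\[
\EE\sup_{\|u\|_H\le1}|\Pi_\tau(K^r_{0,1}u,\phi)-\cE_\phi^r(u)|\lesssim_\phi\tau^c,\qquad
\EE\|\cE^r_\phi\|\lesssim_\phi1,\qquad\EE\|\cE^r_\phi-\cE^0_\phi\|\lesssim_\phi r^c .
\]
\end{prop}

\subsection{A balance law for increments}
Here $\theta_t=fK^r_{0,t}$ with $\|f\|_1,\|f\|_\infty\le1$. These two bounds persist in time, and $\|\theta_t\|_2$ does not increase. By Lemma \ref{lem:nash} and Minkowski's inequality, for $t$ bounded away from zero,
\begin{equation}\label{besov}
\EE\|\delta_y\theta_t\|_2^2\lesssim|y|^\zeta\|f\|_1^2 .
\end{equation}
Write $L\phi=\frac12\sum_jv_j\otimes v_j:D^2\phi$ and $[G]=\frac12\iint G(x,y)|\delta_y\theta_t(x)|^2\dd x\dd y$. For $G=\phi(x)g_t(y)$ with $g_t$ even, put
\begin{gather*}
\bar G=\tfrac12\Big(\phi\int g+\phi*g\Big),\qquad A_jG=g\,v_j\cdot\nabla\phi+\phi\,\delta_yv_j\cdot\nabla g,\\
\cL G=g\,L\phi+\sum_j(v_j\cdot\nabla\phi)(\delta_yv_j\cdot\nabla g)+\phi\,Q_r(y):D^2g .
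\end{gather*}
Then
\begin{equation}\label{ito}
\dd\big(\la\theta^2,\bar G\ra-[G]\big)=\sum_j\big(\la\theta^2,v_j\cdot\nabla\bar G\ra-[A_jG]\big)\dd B^j+\big(\la\theta^2,(\partial_t+L)\bar G\ra-[(\partial_t+\cL)G]\big)\dd t .
\end{equation}
To see this, apply \eqref{weak} and the product rule to $\iint G(x,y)\theta(x)\theta(x+y)\dd x\dd y$. The noise coefficients and the drift are the same integral with $G$ replaced by $A_jG$ and by $(\partial_t+\cL)G$. Now write $2\theta(x)\theta(x+y)=\theta(x)^2+\theta(x+y)^2-|\delta_y\theta(x)|^2$. In each of the first two terms integrate out the other point, using that the $v_j$ and $Q_r$ are divergence-free. By approximation, \eqref{ito} holds for $g=p_\tau$ and $g=\partial_\tau p_\tau$, whose second derivatives are integrable. It also holds for $\phi=1$.

We need two estimates. First, $\int|y|^s|\nabla^k\partial_\tau^ip_\tau|\dd y$ is a multiple of $\tau^{(s-k)/\zeta-i}$ for $s\ge0$ and $k\le2$. So \eqref{Q} and \eqref{besov} give, for $\tau\le1$ and $i=0,1$,
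\begin{equation}\label{drift}
\EE\big|[\cL(\phi\,\partial_\tau^ip_\tau)-\phi\,\partial_\tau^{i+1}p_\tau]\big|\lesssim\tau^{-i}(\tau+\tau^{1/2}+\tau^{\sigma/\zeta})\lesssim\tau^{c-i}.
\end{equation}
Second, let $F=\phi|\delta_y\theta|^2$. It is bounded, so $\|F\|_2^2\lesssim\|F\|_1$. Splitting frequencies at $|k|=\|F\|_1^{-1/d}$ gives
\[
\sum_j|\la F,\delta_yv_j\ra|^2\lesssim|y|^2\int|k|^{\zeta-d}|\hat F(k)|^2\dd k\lesssim|y|^2\|F\|_1^{2\vartheta},\qquad\vartheta:=1-\frac\zeta{2d}\in\Big(\frac12,1\Big).
\]
By Minkowski's inequality,
\begin{equation}\label{mart}
\Big(\sum_j[A_jG]^2\Big)^{1/2}\lesssim\int\big(|g|+|y||\nabla g|\big)\,\|\delta_y\theta\|_2^{2\vartheta}\dd y .
\end{equation}
For $g=p_\tau$, H\"older's inequality bounds the right side by a multiple of $[p_\tau]^\vartheta$.

\begin{lemma}\label{lem:cauchy}
For $\tau\le1$ and $\tau'\in[\tau/2,\tau]$ we have $\EE|\Pi_\tau(\theta_{1/2},\phi)-\Pi_{\tau'}(\theta_{1/2},\phi)|\lesssim\tau^c$.
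\end{lemma}

\begin{proof}
We may assume that $\tau$ is small. Let $\tau\le\Delta\le1/4$ and $I=[\frac12-\Delta,\frac12]$.

\emph{Step 1.} Let $Y_t=[p_{4\Delta}]$ and $m=\EE\operatorname{ess\,sup}_IY<\infty$. Apply \eqref{ito} with $\phi=1$ and $g=p_{4\Delta}$. The energy $\|\theta_t\|_2^2$ does not increase. Also $\EE Y_t\lesssim\Delta$ and $\EE|[Q_r:D^2p_{4\Delta}]|\lesssim1$ by \eqref{besov}. With \eqref{mart} and the Burkholder--Davis--Gundy inequality we get $m\lesssim\Delta+\Delta^{1/2}m^\vartheta$. Therefore $m\lesssim\Delta+\Delta^{d/\zeta}\lesssim\Delta$.

\emph{Step 2.} Apply \eqref{ito} on $I$ with $g_t=\partial_sp_s$ evaluated at $s=\tau'+\frac12-t\in[\tau/2,2\Delta]$. This kernel is even and has integral zero. Hence $(1+|x|^2)|\nabla^k\bar G|\lesssim s^{2/\zeta-1}$ for $k\le2$, and $|\partial_t\bar G|\lesssim s^{2/\zeta-2}$. As $\zeta<2$, the terms containing $\theta^2$ contribute $O(\Delta^c)$ in $L^1(\PP)$. By \eqref{drift} with $i=1$, so does the drift $[(\partial_t+\cL)G]$. Finally
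\[
|g_t|+|y||\nabla g_t|\lesssim(\Delta/\tau)^{1+d/\zeta}\Delta^{-1}p_{4\Delta}.
\]
By \eqref{mart} and Step 1, the remaining martingale contributes $O((\Delta/\tau)^{1+d/\zeta}\Delta^{\vartheta-1/2})$. Thus
\[
\EE\big|\Pi_{\tau'}(\theta_{1/2},\phi)-\Pi_{\tau'+\Delta}(\theta_{1/2-\Delta},\phi)\big|\lesssim(\Delta/\tau)^{1+d/\zeta}\Delta^c .
\]
Replacing $\Pi_{\tau'+\Delta}$ by $\Pi_\Delta$ costs $O(\tau/\Delta)$, by \eqref{besov}. The same holds with $\tau$ in place of $\tau'$. Take $\Delta=\tau^{1-\eta}$ with $\eta$ small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:form} and Theorem \ref{thm:diss}}

\begin{proof}[Proof of Proposition \ref{prop:form}]
Let $D=\Pi_\tau(\cdot,\phi)-\Pi_{\tau'}(\cdot,\phi)$ with $\tau'\in[\tau/2,\tau]$. We also write $D$ for the associated bilinear form.

\emph{Step 1: integrable data.} Assume only $\|f\|_1\le1$. Split $\theta_{1/2}$ at height $M\ge1$. The upper part has $L^1$ norm at most $1\wedge M^{-1}\|\theta_{1/2}\|_2^2$, whose mean is $O(1/M)$. On the time interval $[\frac12,1]$, apply Lemma \ref{lem:cauchy} to the lower part, and apply \eqref{besov} with Cauchy--Schwarz to the other terms. This gives $\EE|D(\theta_1)|\lesssim M^2\tau^c+1/M$. Optimizing in $M$ and transposing the kernel, we get $\EE|D(K^r_{0,1}f)|\lesssim\tau^c\|f\|_1^2$.

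\emph{Step 2: data in $H$.} Let $\|u\|_{L^2(w^{-1})}\le1$, and write $u=u'+u''$ with $u'=u\mathbf 1_{w\le M}$. Then $\|u'\|_1\lesssim M$. By \eqref{weighted}, for every $p\ge1$,
\[
\EE|K^r_{0,1}u'(x)|^2\lesssim w(x)^3,\qquad\EE|K^r_{0,1}u''(x)|^2\lesssim M^{1-p}w(x)^{2p+1}.
\]
The tails of $p_\tau$ beat every power of $w$. So $\EE|D(K^r_{0,1}u)|\lesssim M^2\tau^c+\tau^{-1}M^{(1-p)/2}$. Take $M=\tau^{-c/4}$ and $p$ large. By polarization,
\[
\EE|D(K_{0,1}^ru,K_{0,1}^r\tilde u)|\lesssim\tau^c\|u\|_H\|\tilde u\|_H .
\]

\emph{Step 3: uniformity in $u$.} Apply \eqref{zoom} twice. Up to a fixed dilation, $K^r_{0,1}$ is an operator $K'$ of the same kind composed with an independent operator $J$. Since $J$ is a product of two independent Hilbert--Schmidt operators, its singular values satisfy $\EE(\sum_is_i)^2\lesssim1$. Let $u_i$ be its left singular vectors. For the dilated form $D'$,
\[
\sup_{\|u\|_H\le1}|D'(K'Ju)|\le\sum_{i,j}s_is_j|D'(K'u_i,K'u_j)| .
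\]
Conditioning on $J$ and using Step 2, we see that the mean of this supremum is $O(\tau^c)$.

\emph{Step 4.} Summing over dyadic $\tau$ gives a limiting form $\cE^r_\phi$ and the first bound. The second follows from the case $\tau=1$ and \eqref{weighted}. By \eqref{stab} we have $\EE\|\cE^r_\phi-\cE^0_\phi\|\lesssim\tau^c+\tau^{-1}r^{c}$ for all $\tau\le1$, which gives the third.

The expression in \eqref{epsdef}, tested with $\phi$, equals $\tau^{-1}\int_0^\tau\Pi_s\dd s$. By the first bound, $\int_0^1\|\Pi_s-\cE_\phi^r\|s^{-1-c/2}\dd s$ is almost surely finite. So these averages converge to $\cE^r_\phi$ in norm, almost surely. The measures in \eqref{epsdef} are non-negative, so countably many $\phi$ suffice for vague convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diss}]
Fix $r\le1$ with $r^\zeta\le t$. Realize the rescaled reversed noise as $W^r$. By \eqref{repr}, $\theta_t(r\,\cdot)=K^r_{0,1}u$, where $u$ is a random translate of $\theta_{t-r^\zeta}(r\,\cdot)$. So $\eps[\theta_t]$ exists. If $\theta_0\in L^2$, then $\|u\|_H\le C_r\|\theta_0\|_2$. In that case $\Pi_\tau(\theta_t,\phi)\to\la\eps[\theta_t],\phi\ra$ in $L^1(\PP)$, uniformly for $t\ge r^\zeta$.

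Let $\|\theta_0\|_1,\|\theta_0\|_\infty\le1$. Formulas \eqref{besov}--\eqref{mart} hold in the Eulerian frame as well, with $W=\sum_jv_jB^j$ and $v_j=\sigma_j^1$. Use \eqref{ito} with $g=p_\tau$ and let $\tau\to0$. The quantity $[p_\tau]$ is bounded and has mean $O(\tau)$. So $[G]$ and the martingale with coefficients $[A_jG]$ vanish in the limit. By \eqref{drift} with $i=0$, for $0<t_1<t_2$,
\begin{equation}\label{energy}
\int_{t_1}^{t_2}\la\eps[\theta_t],\phi\ra\dd t=\la\theta_{t_1}^2-\theta_{t_2}^2,\phi\ra+\sum_j\int_{t_1}^{t_2}\la\theta^2,v_j\cdot\nabla\phi\ra\dd B^j+\int_{t_1}^{t_2}\la\theta^2,L\phi\ra\dd t .
\end{equation}
Both sides are continuous from $\theta_0\in L^2$ to $L^1(\PP)$, so \eqref{energy} holds for all $\theta_0\in L^2$. It is the local energy balance that characterizes $\mathcal D[\theta]$ in \cite[Section 2.4]{DGP25}.
\end{proof}

\begin{cor}\label{cor:nontrivial}
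With positive probability, $\eps[K^0_{0,1}u]\ne0$ for some $u\in H$.
\end{cor}

\begin{proof}
Suppose not. Let $f\in C_c^\infty$ be a probability density and $\theta_t=fK^0_{0,t}$. By transposition and scaling, $\eps[\theta_t]=0$ almost surely for each $t>0$. The derivation of \eqref{energy} also applies in the moving frame with $r=0$. Take expectations there, with cutoffs $\phi(\cdot/R)$, for which $|L\phi(\cdot/R)|\lesssim R^{-\zeta}$. It follows that $\EE\|\theta_t\|_2^2$ is constant for $t>0$. But it is $O(t^{-d/\zeta})$ by Lemma \ref{lem:nash} and \eqref{scaling}. So $\theta_t=0$, contradicting $\int\theta_t=1$.
\end{proof}

\section{Simplicity of the leading exponent}\label{sec:simple}

By \eqref{HS} and Kingman's theorem, $n^{-1}\log\|T^{(n)}\|$ and $n^{-1}\log\|T_{-1}\cdots T_{-n}\|$ converge almost surely to the same constant. We write it as $-h\log\lambda$, with $h\le\infty$. The goal of this section is the following.

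\begin{prop}\label{prop:simple}
We have $h\le1$, and the exponent $-h\log\lambda$ has multiplicity one.
\end{prop}

\subsection{The dipole moment}

\begin{lemma}\label{lem:dipole}
Let $r\in[0,1]$, $\nu\in H^*\setminus\{0\}$, $\nu_t=\nu K^r_{0,t}$ and $q_t=\int y\,\nu_t(y)\dd y$. Almost surely, $q_t\neq0$ for all $t>0$, and $q_t$ does not tend to zero as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{weak}, $q$ is a continuous square integrable martingale. Since $\int\nu_t=0$, its covariation matrix has density
\[
\Sigma_t=\int\Big|\int e^{-ik\cdot y}\nu_t(y)\dd y\Big|^2E_r(k)P_k^\perp\dd k .
\]
Each $P_k^\perp$ has trace $d-1$ and norm one. So $\operatorname{tr}\Sigma_t\ge(d-1)\|\Sigma_t\|\ge2\|\Sigma_t\|$. As long as $q\ne0$, the drift of $\log|q|$ is
\[
\frac{1}{2|q|^2}\Big(\operatorname{tr}\Sigma-2\,\frac{q\cdot\Sigma q}{|q|^2}\Big)\ge0 .
\]
A continuous local martingale is a time-changed Brownian motion, so it cannot tend to $-\infty$ in finite or infinite time. Hence $q$ cannot converge to zero after a rational time at which it is non-zero. Such rational times accumulate at $0$. Indeed $\nu_t\neq0$ for small $t$ by weak continuity, and then $\Sigma_t\ne0$ because $E_r>0$.
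\end{proof}

\begin{cor}\label{cor:h}
We have $h\le1$.
\end{cor}

\begin{proof}
Start the solution of Lemma \ref{lem:dipole} at time $1$, with $r=0$. Its value at time $\lambda^{n\zeta}$, viewed at scale $\lambda^n$, is $\nu^{(n)}=(T_{-1}\cdots T_{-n})^*\nu$. By Doob's inequality and \eqref{HS},
\[
\EE\Big[\sup_{\lambda^{n\zeta}\le t\le\lambda^{(n+1)\zeta}}|q_t|^2\ \Big|\ \xi_{\ge-n}\Big]\lesssim\lambda^{2n}\|\nu^{(n)}\|_{H^*}^2 .
\]
If $h>1$, the right side is almost surely summable. Then the suprema are summable too, so $q_t\to0$. This contradicts the lemma.
\end{proof}

\subsection{Stirring to rank one}
For $\nu\in H^*$ put $\nu^\lambda=\lambda^d\nu(\lambda\,\cdot)\in L^2(w^{10d})$. Then $T_0^*\nu=P\nu^\lambda$, where $P\mu:=\mu K^0_{\lambda^{-\zeta},1}$. By \eqref{weighted}, $P$ is a random Hilbert--Schmidt operator from $L^2(w^4)$ to $L^2(w)$. Let $\mathcal A$ be the set of compactly supported functions with integral zero and supremum norm at most one.

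We use a theorem of Brenier and Gangbo \cite{BG03}. Let $M(x,y)$ be a doubly stochastic kernel on a cube of $\R^d$, $d\ge2$. Then $M(x,y)\dd x\dd y$ is a weak limit of measures $(\mathrm{id},\Phi)_\#\mathrm dx$, where each $\Phi$ is the time-one map of a smooth, time-dependent, divergence-free field supported inside the cube.

\begin{lemma}\label{lem:control}
Let $\nu_1,\dots,\nu_m\in H^*$, and let $\mathcal S\subset(H^*)^m$ be the support of the law of $(T_0^*\nu_i)_{i\le m}$. Let $P_0$ lie in the support of the law of $P$, and let $f,g\in\mathcal A$. Then there are $\omega_{i,R}\in H^*$, tending to zero as $R\to\infty$, such that for all large $R$ and all $s\in[-1,1]$
\[
(2R)^{-d}\big(s\la\nu_i^\lambda,f\ra P_0g+\omega_{i,R}\big)_{i\le m}\in\mathcal S .
\]
\end{lemma}

\begin{proof}
Write $\mu_i=\nu_i^\lambda$. Shift time so that $P\mu=\mu K^0_{0,t_*}$, with $t_*=1-\lambda^{-\zeta}$.

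\emph{Step 1.} Let $\Phi_s$ be the flow of a smooth, compactly supported, divergence-free field $b$, and suppose that $\Phi=\Phi_1$ fixes the origin. We claim that $(P_0(\mu_i\circ\Phi^{-1}))_i\in\mathcal S$.

The field $\tilde b(s,y)=b(s,y+\Phi_s(0))-b(s,\Phi_s(0))$ has flow $\Phi_s-\Phi_s(0)$. It equals $\sum_jc_j(s)v_j$, where $\sum_jc_j(s)^2$ is a multiple of $\|b(s)\|_{\dot H^{d/2+\alpha}}^2$. By the Cameron--Martin theorem there is a measure $\PP_\delta$, equivalent to $\PP$, under which \eqref{weak} acquires the drift $\delta^{-1}\tilde b(t/\delta)$ on $[0,\delta]$. The later noise is unchanged.

Fix $\mu=\mu_i$, and put $\mu_\delta=\mu K^0_{0,\delta}$ and $\mu'=\mu\circ\Phi^{-1}$. Test the equation with a function transported by the drift. This gives $\la\mu_\delta,\phi\ra=\la\mu',\phi\ra+O(\delta^{1/2})$ in $L^2(\PP_\delta)$, for $\phi\in C_c^\infty$. Since $\|\mu_\delta\|_2\le\|\mu\|_2=\|\mu'\|_2$, we obtain $\EE_\delta\|\mu_\delta-\mu'\|_2^2\to0$. Next, $\mu_\delta^2\le\mu^2K^0_{0,\delta}$. Testing the equation for the right side with $w^2$ and using Gronwall's lemma, we bound $\EE_\delta\|\mu_\delta\|_{L^2(w^2)}^2$ uniformly in $\delta$. Hence $\EE_\delta\|\mu_\delta-\mu'\|^2_{L^2(w)}\to0$.

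By \eqref{moment}, $P\mu-\mu'K^0_{\delta,t_*}\to0$ in mean square under $\PP_\delta$. The same argument with $b=0$ shows that $\mu'K^0_{\delta,t_*}\to P\mu'$ under $\PP$. So the $\PP_\delta$-law of $(P\mu_i)_i$ converges to the $\PP$-law of $(P\mu_i')_i$. The former is carried by the closed set $\mathcal S$, hence so is the latter. The claim follows.

\emph{Step 2.} Let $\mathsf Q=[-R,R]^d$ contain the supports of $f$ and $g$. The kernel
\[
M(x,y)=(2R)^{-d}(1+sf(x)g(y))
\]
is doubly stochastic on $\mathsf Q$. Approximate it by maps $\Phi$ as in \cite{BG03}. We may assume $\Phi(0)=0$, by composing with a flow supported in a thin tube, which changes $\Phi$ on a set of small measure. Then $\mu_i\circ\Phi^{-1}$ converges weakly in $L^2(w^4)$ to
\[
(2R)^{-d}s\la\mu_i,f\ra g+\omega'_{i,R},\qquad\omega'_{i,R}=\mu_i\mathbf 1_{\mathsf Q^c}-(2R)^{-d}\mathbf 1_{\mathsf Q}\int_{\mathsf Q^c}\mu_i .
\]
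Since $\mu_i\in L^2(w^{10d})$, we have $\|\omega'_{i,R}\|_{L^2(w^4)}=O(\exp(-R^{1-\alpha}))$. The operator $P_0$ is compact and $\mathcal S$ is closed. So the lemma holds with $\omega_{i,R}=(2R)^dP_0\omega_{i,R}'$.
\end{proof}

\begin{cor}\label{cor:support}
Let $\nu\in H^*\setminus\{0\}$, and let $u\in H$ satisfy $\PP(T_0u\ne0)>0$. Then the support of the law of $\la\nu,T_0u\ra$ contains a neighbourhood of $0$.
\end{cor}

\begin{proof}
A function orthogonal to $\mathcal A$ is constant. So we can choose $P_0$, $f$ and $g$ with $\la\nu^\lambda,f\ra\la P_0g,u\ra\ne0$. Fix $R$ large in Lemma \ref{lem:control} and let $s$ vary.
\end{proof}

\subsection{Proof of Proposition \ref{prop:simple}}
We use two results from ergodic theory. The first is the multiplicative ergodic theorem for compact operators over an invertible ergodic base \cite{Ru82,GTQ14,GTQ15}. It applies because $\EE\log^+\|T_0\|<\infty$ and $h<\infty$. It gives a measurable splitting $H=H^{\rm top}\oplus H^{\rm low}$ with the following properties.
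\begin{itemize}
\item The space $H^{\rm top}$ has a constant dimension $m\in[1,\infty)$, the multiplicity. The operator $T_0$ maps it onto $H^{\rm top}\circ\sS$, and its non-zero vectors have exponent $-h\log\lambda$.
\item The space $H^{\rm low}$ consists of the vectors with smaller exponent, and $T_0$ maps it into $H^{\rm low}\circ\sS$. The norm of $T^{(n)}$ on it also has a smaller exponent.
\item The norm of the projection onto $H^{\rm top}$ along $H^{\rm low}$ is slowly varying.
\item The annihilator of $H^{\rm top}$ is the corresponding low space of the products $(T_{-1}\cdots T_{-n})^*$.
\end{itemize}
In particular $H^{\rm low}$ depends only on $\xi_{\ge0}$, and $H^{\rm top}$ only on $\xi_{<0}$.

The second is Ledrappier's theorem \cite{Le86}, \cite[Theorem 7.2]{Vi14}. Let $A$ be a $GL_m(\R)$-valued function over a probability preserving map $S$, not necessarily invertible. Suppose that $\log^+\|A^{\pm1}\|$ are integrable and that all Lyapunov exponents are equal. If the fibre measures $\eta$ define an invariant probability measure for the projective skew product, then $A_*\eta=\eta\circ S$ almost surely.

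\begin{proof}[Proof of Proposition \ref{prop:simple}]
By Corollary \ref{cor:h}, it remains to show that $m=1$.

\emph{Step 1: a stationary measure.} Consider the $\xi_{<0}$-measurable random probability measures on the projective space of $H^{\rm top}$. In a measurable orthonormal frame they form a convex set, compact in the weak-$*$ topology. The map $\mu\mapsto(T_{-1})_*(\mu\circ\sS^{-1})$ is affine and continuous and preserves this set, so it has a fixed point. Let $\varrho$ be the mean of this fixed point. It is a deterministic probability measure on the lines of $H$. By independence of $\xi_{<0}$ and $\xi_{\ge0}$, we have $\EE[(T_0)_*\varrho]=\varrho$, and almost surely $\varrho(H^{\rm low})=0$.

\emph{Step 2: the invariance principle.} Choose a $\xi_{\ge0}$-measurable orthonormal basis of the annihilator of $H^{\rm low}$. It defines a map $\pi:H\to\R^m$ with kernel $H^{\rm low}$. Put $\pi_1=\pi\circ\sS$. Then $\pi_1T_0=A\pi$ for an invertible matrix $A$ that depends only on $\xi_{\ge0}$, and $\|A\|\le\|T_0\|$.

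All exponents of $A$ equal $-h\log\lambda$, because the projection is slowly varying. In particular the Birkhoff averages of $\log|\det A|$ have a finite limit. So $\log|\det A|$ is integrable, and therefore so is $\log^+\|A^{-1}\|$. Let $\eta=\pi_*\varrho$. By Step 1,
\[
\EE[A_*\eta\mid\xi_{\ge1}]=(\pi_1)_*\EE[(T_0)_*\varrho]=\eta\circ\sS .
\]
So $\eta$ defines an invariant measure over the one-sided shift. Ledrappier's theorem gives
\begin{equation}\label{rigid}
(\pi_1T_0)_*\varrho=(\pi_1)_*\varrho\qquad\text{almost surely.}
\end{equation}

\emph{Step 3: conclusion.} Fix a value $\pi_1=(\la\nu_i,\cdot\ra)_{i\le m}$ for which \eqref{rigid} holds for almost every $T_0$. Almost surely $T_0u\ne0$ for $\varrho$-almost every $u$. So there is $P_0$ in the support of the law of $P$ such that, for $\varrho$-almost every $u$, the numbers $\la P_0g,u\ra$ with $g\in\mathcal A$ are not all zero. A generic linear combination of sufficiently many elements of a dense sequence in $\mathcal A$ then gives one $g\in\mathcal A$ with
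\[
\varrho\{u:\la P_0g,u\ra\ne0\}>1/2 .
\]
Take $f\in\mathcal A$ with $z_f:=(\la\nu_i^\lambda,f\ra)_i\ne0$. By Lemma \ref{lem:control}, the map $u\mapsto\la P_0g,u\ra z_f$ is a limit of multiples of maps $\pi_1T_0$ that satisfy \eqref{rigid}. Hence $(\pi_1)_*\varrho$ gives mass greater than $1/2$ to the line through $z_f$. The $\nu_i$ are linearly independent, so every line of $\R^m$ arises in this way. There can thus be only one line, and $m=1$.
\end{proof}

\subsection{The universal profile}
Choose a $\xi_{<0}$-measurable unit vector $e$ spanning $H^{\rm top}$. Choose a $\xi_{\ge0}$-measurable unit vector $e^*\in H^*$ with kernel $H^{\rm low}$. Put $e_n=e\circ\sS^n$ and $e_n^*=e^*\circ\sS^n$. Define non-zero numbers $b_n$ and $\beta_n$ by
\[
T^{(n)}e=b_ne_n,\qquad\beta_n=\la e_n^*,T^{(n)}e\ra=b_n\la e_n^*,e_n\ra .
\]
Then $b_n$ depends only on $\xi_{<n}$, and $|b_n|=\lambda^{-hn+o(n)}$. The ratio $\beta_{n+1}/\beta_n=A\circ\sS^n$ depends only on $\xi_{\ge n}$. As in Step 2 above, $\log|b_1|$ and $\log|\beta_1/\beta_0|$ are integrable with mean $-h\log\lambda$. We define
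\[
\Theta:=K^0_{0,1}e-(K^0_{0,1}e)(0).
\]
By \eqref{zoom},
\begin{equation}\label{selfsim}
\Theta(\lambda^{-n}\,\cdot)=b_n\,\Theta\circ\sS^n .
\end{equation}

\begin{lemma}\label{lem:profile}
For each ball $B_R$ centred at the origin, $\eps[\Theta](B_R)$ and $\|\Theta\|_{L^2(B_R)}$ are almost surely positive and slowly varying.
\end{lemma}

\begin{proof}
The events $\{\eps[\Theta](B_R)=0\}$ are monotone in $R$. By \eqref{selfsim} they are shifts of one another along the radii $\lambda^nR$. So they coincide almost surely, and they have probability $0$ or $1$.

Suppose that $\eps[\Theta]=0$ almost surely. The operator $K^0_{0,1}$ is independent of $e$. So, almost surely, the closed subspace $\{u:\eps[K^0_{0,1}u]=0\}$ carries the law of $e$. But $T_0e$ is a non-zero multiple of $e_1$, so by Corollary \ref{cor:support} no proper closed subspace carries this law. This contradicts Corollary \ref{cor:nontrivial}.

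If $\Theta$ vanished on $B_R$, so would $\eps[\Theta]$. Thus both quantities are positive. By \eqref{selfsim} each of them satisfies $Z\circ\sS\lesssim(1+b_1^{-2})Z$, which gives slow variation.
\end{proof}

\section{Decoupling of the amplitude}\label{sec:ampl}

We now show that $b_n$, including its sign, becomes independent of the noise at scale $\lambda^{-n}$. The argument is the proof of exactness of a group extension, in the spirit of \cite{AD00}.

Let $\GG$ be the multiplicative group $\R\setminus\{0\}$. By a \emph{test function} we mean a $\xi_{<0}$-measurable random function $G:\GG\to[-1,1]$ with $|G(s)-G(s')|\le|\log(s/s')|$ whenever $ss'>0$.

\begin{prop}\label{prop:decouple}
Let $F$ be a bounded random variable, and let $\psi$ be a $\GG$-valued one, both functions of $\xi$. Then, uniformly over test functions,
\[
\EE\big[F\circ\sS^n\ G(b_n\,\psi\circ\sS^n)\big]-\EE F\ \EE G(b_n)\to0\qquad\text{as }n\to\infty .
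\]
\end{prop}

\begin{proof}
Give $\Omega\times\GG$ the product of $\PP$ and Haar measure. Let $\mathcal G_n=\sigma(\xi_{<0},\xi_{\ge n},s\beta_n)$, where $s$ is the coordinate in $\GG$. These $\sigma$-fields decrease, because $\beta_{n+1}/\beta_n$ depends only on $\xi_{\ge n}$.

\emph{Step 1: a bounded function $J(\xi,s)$ that is measurable for every $\mathcal G_n$ does not depend on $s$.} After convolution on $\GG$, we may assume that $J$ is uniformly Lipschitz in $s$. Let $\xi'$ be an independent copy of $\xi$. Let $\xi^{(j)}$ be $\xi$ with $\xi_j$ replaced by $\xi_j'$. Measurability for $\mathcal G_{j+1}$ gives
\[
J(\xi^{(j)},s)=J(\xi,sR_j),\qquad R_j=\frac{\la e^*_{j+1},T'_je_j\ra}{\la e^*_{j+1},T_je_j\ra}.
\]
Approximate $J$ by functions of finitely many coordinates. This shows that the left side tends to $J(\xi,s)$ in $L^1$ as $j\to\infty$. The $R_j$ are the shifts of one function of $(\xi,\xi')$, so they become independent of $J$. Hence $J(\xi,s)=J(\xi,sR)$ almost surely, where $R$ is an independent copy of $R_0$.

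Given $(e_1^*,e_0)$, the numerator and the denominator of $R_0$ are independent and non-zero. By Corollary \ref{cor:support} their supports contain a neighbourhood of $0$. So $R$ has full support in $\GG$, and the claim follows.

\emph{Step 2.} Let $q$ be a probability density on $\GG$, and let $z\in\GG$. Then
\[
\EE\int J(\xi,s)\big(q(s/z)-q(s)\big)\frac{\mathrm ds}{|s|}\to0,
\]
uniformly over $\mathcal G_n$-measurable $J$ with $|J|\le1$. Otherwise a weak-$*$ limit point would contradict Step 1. Take $J=F\circ\sS^n\,G(s\beta_n)$ and let $q$ concentrate at $1$. If $F$ depends only on $\xi_{\ge0}$, we obtain
\begin{equation}\label{inv}
\sup_G\big|\EE\big[F\circ\sS^n\,\big(G(\beta_nz)-G(\beta_n)\big)\big]\big|\to0 .
\end{equation}

\emph{Step 3.} By approximation with simple functions, \eqref{inv} holds with $\psi\circ\sS^n$ in place of $z$, whenever $\psi$ depends only on $\xi_{\ge0}$. Next let $F$ and $\psi$ depend only on $\xi_{\ge-k}$. Both $\beta_n\,\psi\circ\sS^n$ and $\beta_n$ equal $\beta_{n-k}$ times a shifted function of $\xi_{\ge0}$. So both can be replaced by $\beta_{n-k}$, and the same conclusion holds. By approximation in probability, it holds for all $F$ and $\psi$.

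Since $b_n=\beta_n/\la e^*_n,e_n\ra$, the first expectation in the proposition is asymptotically the same for all $\psi$. We may assume that $F$ depends only on $\xi_{\ge-k}$. Choose $\psi=1/(b_k\circ\sS^{-k})$, so that $b_n\,\psi\circ\sS^n=b_{n-k}$. The expectation then factorizes as $\EE F\,\EE G(b_{n-k})$. The case $F=1$ lets us replace $b_{n-k}$ by $b_n$.
\end{proof}

\begin{cor}\label{cor:spread}
For every $L$ we have $\sup_m\PP(|\log|b_n|-m|\le L)\to0$. Moreover $h>1-\alpha$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:decouple} with constant $\psi$, any finite number of disjoint translates of a bump function of $\log|b_n|$ have asymptotically equal means. This proves the first claim.

For $\nu\in H^*$ of norm one, let $\nu^{(n)}=(T_{-1}\cdots T_{-n})^*\nu$. It has the law of
\[
\int\nu(x)\big(K^0_{\lambda^{-n\zeta},1}(\lambda^{-n}x,\cdot)-K^0_{\lambda^{-n\zeta},1}(0,\cdot)\big)\dd x .
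\]
So $\EE\|\nu^{(n)}\|_2^2\lesssim\lambda^{-n\zeta}$ by Lemma \ref{lem:nash}. From $w\le M+w^2/M$ and \eqref{HS},
\[
\EE\|\nu^{(n)}\|_{H^*}^2\le CM\lambda^{-n\zeta}+CM^{-1}\EE\|\nu^{(n-1)}\|_{H^*}^2 .
\]
Taking $M$ large gives $\EE\|\nu^{(n)}\|_{H^*}^2\lesssim\lambda^{-n\zeta}$. We may use $\nu=e^*$, which is independent of $\xi_{<0}$. This gives $\EE\,e^{2S_n}\lesssim1$, where $S_n=\log|\beta_n/\beta_0|+n(1-\alpha)\log\lambda$.

If $h\le1-\alpha$, then $\EE S_n\ge0$, and so $\EE|S_n|\le2\EE S_n^+\lesssim1$. Then $\log|b_n|+n(1-\alpha)\log\lambda$ is tight, which contradicts the first claim.
\end{proof}

\section{Refined similarity}\label{sec:rsh}

We return to \eqref{STE}. By translation and a rescaling by a power of $\lambda$, we may assume that $x=0$ and $t\ge2$. Realize the reversed noise $\check W$ on $[0,t]$ as the noise $W^1$ of Section \ref{ssec:frame}. For a tempered datum put
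\[
u_0=\theta_{t-1}(X_1+\cdot)\in H,\qquad\tilde T_n=T^{\lambda^{-n}}\circ\sS^n,\qquad u_{n+1}=\tilde T_nu_n .
\]
By \eqref{repr} and \eqref{zoom}, up to an additive constant,
\begin{equation}\label{field}
\theta_t(\lambda^{-n}\,\cdot)=(K_{0,1}^{\lambda^{-n}}\circ\sS^n)\,u_n .
\end{equation}

\subsection{The leading term}

\begin{lemma}\label{lem:expansion}
There is an almost surely non-zero $\ell\in H^*$ such that, with $a=\la\ell,u_0\ra$,
\[
\|u_n/b_n-a\,e_n\|_H=O(\lambda^{-cn})\qquad\text{almost surely.}
\]
The line spanned by $\ell$ depends only on $\xi_{\ge0}$.
\end{lemma}

\begin{proof}
Let $\Lambda_{j,n}=(b_j/b_n)T_{n-1}\cdots T_j$ and $\ell_j=e_j^*/\la e_j^*,e_j\ra$. For small $c$ the variable
\[
Z=\sup_{n\ge0}\lambda^{cn}\|T^{(n)}|_{H^{\rm low}}\|/|b_n|
\]
is finite. It satisfies $1\le Z\le\max(1,\lambda^c\|T_0\|/|b_1|)\,Z\circ\sS$, so it is slowly varying. Hence, almost surely,
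\begin{equation}\label{gap}
\|\ell_j\|\le e^{o(j)},\qquad\|\Lambda_{j,n}u-\la\ell_j,u\ra e_n\|\le e^{o(j)}\lambda^{-c(n-j)}\|u\| .
\end{equation}
By \eqref{HS} and the Borel--Cantelli lemma, the operators $D_j=(b_j/b_{j+1})(\tilde T_j-T_j)$ have norm $O(\lambda^{-cj})$.

For $u\in H$ and $k\ge0$, let $z_n=(b_k/b_n)\tilde T_{n-1}\cdots\tilde T_ku$. Then
\[
z_n=\Lambda_{k,n}u+\sum_{k\le j<n}\Lambda_{j+1,n}D_jz_j .
\]
Gronwall's lemma gives $\sup_n\|z_n\|\le e^{o(k)}\|u\|$. By \eqref{gap}, $z_n-\la\tilde\ell_k,u\ra e_n$ decays exponentially, where
\[
\la\tilde\ell_k,u\ra=\la\ell_k,u\ra+\sum_{j\ge k}\la\ell_{j+1},D_jz_j\ra .
\]
Taking $u=e_k$ shows that $\tilde\ell_k\ne0$ for all large $k$.

The kernel of $\tilde\ell_k$ consists of the vectors whose exponent under $\tilde T_{n-1}\cdots\tilde T_k$ is below $-h\log\lambda$. So it depends only on $\xi_{\ge k}$. Finally, $\ell:=\tilde\ell_0$ is a non-zero multiple of $(\tilde T_{k-1}\cdots\tilde T_0)^*\tilde\ell_k$. Up to a dilation, this vector is obtained by evolving $\tilde\ell_k$ with $K^1_{\lambda^{-k\zeta},1}$, which is independent of $\xi_{\ge k}$. By Lemma \ref{lem:dipole} it is almost surely non-zero on $\{\tilde\ell_k\ne0\}$. Let $k\to\infty$.
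\end{proof}

\begin{lemma}\label{lem:nondeg}
If $\theta_0$ is non-degenerate, then $a\ne0$ almost surely.
\end{lemma}

\begin{proof}
Condition on $\xi_{\ge0}$. Let $\mu_1$ be a non-zero multiple of $\ell(\cdot-X_1)$, chosen as a function of $\xi_{\ge0}$, and put $\mu_s=\mu_1\check\sK_{1,s}$. Then $a$ is a non-zero multiple of $\la\mu_t,\theta_0\ra$, and $\mu_t\ne0$ almost surely by Lemma \ref{lem:dipole}. The map $s\mapsto\mu_s$ is weakly continuous in $L^2(\Omega\times\R^d)$. By Lemma \ref{lem:nash} and the identity $\EE[\mu_t\mid\mu_s]=e^{(t-s)C(0):D^2/2}\mu_s$, it is strongly continuous for $s>1$. By interpolation the same holds with any polynomial weight.

\emph{Step 1.} Let $f$ be smooth, with $f$, $\nabla f$ and $D^2f$ of polynomial growth. We claim that almost surely on $\{\la\mu_t,f\ra=0\}$,
\begin{equation}\label{locality}
\la\mu_t,b\cdot\nabla f\ra=0\qquad\text{for all divergence-free }b\in C_c^\infty .
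\end{equation}
We freeze the coefficients, as in \cite{FP10}. The It\^o process $Y_s=\la\mu_s,f\ra$ has a diffusion coefficient $\varsigma_s$, with respect to $\check W$, that is continuous in mean square. Its drift is bounded in mean square. So
\[
Y_t=Y_{t-\delta}+\delta^{1/2}|\varsigma_{t-\delta}|N+o(\delta^{1/2})\qquad\text{in }L^2(\PP),
\]
with $N$ a standard Gaussian independent of the past at time $t-\delta$. The set $\{|Y_{t-\delta}+\delta^{1/2}|\varsigma_{t-\delta}|N|\le\eta^2\delta^{1/2}\}$ has conditional probability $O(\eta)$ when $|\varsigma_{t-\delta}|\ge\eta/2$. Letting $\delta\to0$, we get $\PP(Y_t=0,\,|\varsigma_t|>\eta)\lesssim\eta$. Thus $\varsigma_t=0$ almost surely on $\{Y_t=0\}$. Since $E>0$, this means that the divergence-free part of $\mu_t\nabla f$ vanishes, which is \eqref{locality}. Equivalently, $\nabla\mu_t\wedge\nabla f=0$ in the sense of distributions.

\emph{Step 2.} Apply Step 1 to $f=\theta_0$, and then to $f=b\cdot\nabla\theta_0$ for countably many $b$. On $\{a=0\}$ we get
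\[
\nabla\mu_t\wedge\nabla\theta_0=0,\qquad\nabla\mu_t\wedge\nabla(b\cdot\nabla\theta_0)=0 .
\]
Suppose $\nabla\theta_0(x_0)\ne0$. Choose $b=M(x-x_0)$ near $x_0$, with $M$ traceless and $M^{\mathsf T}\nabla\theta_0(x_0)$ not parallel to $\nabla\theta_0(x_0)$. The two smooth gradients are then linearly independent near $x_0$, so $\nabla\mu_t=0$ there. Hence $\mu_t$ is constant on the connected set $\{\nabla\theta_0\ne0\}$, which has full measure. So $\mu_t=0$, and this has probability zero.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:align}]
Insert Lemma \ref{lem:expansion} into \eqref{field}. Use \eqref{weighted}, \eqref{stab}, Proposition \ref{prop:form} and the Borel--Cantelli lemma. For any tempered datum and any $\phi\in C_c^\infty$ we obtain, almost surely,
\begin{equation}\label{as}
\begin{aligned}
\|\theta_t(\lambda^{-n}\,\cdot)-\theta_t(0)-ab_n\,\Theta\circ\sS^n\|_{L^2(B_1)}&=O(|b_n|\lambda^{-cn}),\\
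\la\eps[\theta_t(\lambda^{-n}\,\cdot)],\phi\ra-a^2b_n^2\,\la\eps[\Theta\circ\sS^n],\phi\ra&=O(b_n^2\lambda^{-cn}).
\end{aligned}
\end{equation}
Note that $\la\eps[\theta_t(r\,\cdot)],\chi\ra=r^\zeta\eps_r$. Since $|b_n|=\lambda^{-hn+o(n)}$, Lemmas \ref{lem:profile} and \ref{lem:nondeg} give the three asymptotic relations along $r=\lambda^{-n}$. Here $\varkappa=a'/a$, where $a'$ is the coefficient of $\theta'$. Other radii follow by comparison with neighbouring powers of $\lambda$. The bounds on $h$ are Corollaries \ref{cor:h} and \ref{cor:spread}, and the last assertion of the theorem also follows from Corollary \ref{cor:spread}.

Since $2h>\zeta$, the local averages of $\eps[\theta_t']$ at any given point tend to zero almost surely. By Fubini's theorem and Lebesgue differentiation, this measure is singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Positivity of $\eps_r$ is contained in Theorem \ref{thm:align}. For $\rho\in[1,\lambda]$ let
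\[
\psi_\rho=\la\eps[\Theta(\rho\,\cdot)],\chi\ra^{1/2}>0,\qquad N_\rho=\Theta(\rho\,\cdot)/\psi_\rho,\qquad\mathbf N^\pm_\rho=(\pm N_\rho,\eps[N_\rho]).
\]
Let $\mathsf P_\rho$ be the average of the laws of $\mathbf N_\rho^+$ and $\mathbf N_\rho^-$. It does not depend on $E$, $\theta_0$, $t$ or $x$.

\emph{Step 1: subsequences.} Any sequence $r\to0$ has a subsequence of the form $r=\rho_r\lambda^{-n}$ with $\rho_r\to\rho$. Put $Z_n=ab_n\,\psi_\rho\circ\sS^n$. The bounds \eqref{weighted} and \eqref{stab} hold at every point. Also $y\mapsto K^0_{0,1}(y,\cdot)$ is continuous into $L^2(\Omega;L^2(w))$, by Lemma \ref{lem:nash} and \eqref{weighted}. So the argument for \eqref{as} gives, in probability,
\[
\bV_r=\mathbf N_\rho^{\sgn Z_n}\circ\sS^n+o(1),\qquad\log\eps_r=2\log|Z_n|-\zeta\log r+o(1).
\]
With $F_\pm=\frac12(\Psi(\mathbf N_\rho^+)\pm\Psi(\mathbf N_\rho^-))$, it follows that
\begin{equation}\label{psi}
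\Psi(\bV_r)=F_+\circ\sS^n+\sgn(Z_n)\,F_-\circ\sS^n+o(1)\qquad\text{in }L^1(\PP).
\end{equation}
Approximate $\mathbf 1_A$ and $a\in\GG$ in probability by functions of $\xi_{<m}$, with $m$ large, and write $b_n=b_m\,(b_{n-m}\circ\sS^m)$. Apply Proposition \ref{prop:decouple}, shifted by $m$, to the two test functions
\[
G_+(s)=\tfrac12\mathbf 1_A\,g\big(2\log|ab_ms|-\zeta\log r\big),\qquad G_-(s)=\sgn(ab_ms)\,G_+(s).
\]
The term with $F_+$ factorizes, uniformly in $g$. The term with $F_-$ tends to zero, because $G_-$ is odd while the proposition gives the same asymptotics for $\psi_\rho$ and $-\psi_\rho$. This proves (1) and (2) along the subsequence, with limit law $\mathsf P_\rho$.

\emph{Step 2: the limit does not depend on $\rho$.} The field $\theta_{\rho^\zeta s}(\rho y)$ solves \eqref{STE} with spectrum $E_\rho$ and a non-degenerate datum. Its normalized increments at scale $\lambda^{-n}$ are those of $\theta$ at scale $\rho\lambda^{-n}$. Step 1 applied to both solutions gives $\mathsf P_\rho=\mathsf P_1$. We let $\bV$ have this law, and (1) and (2) follow.

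\emph{Step 3: distant scales.} We argue by induction on $k$. Let $n'$ and $n$ be the levels of $r_{k-1}$ and $r_k$, so that $n-n'\to\infty$. By \eqref{psi}, the product $\prod_{i<k}\Psi_i(\bV_{r_i})$ is arbitrarily close in $L^1$ to a function of $\xi_{<n'+m_0}$, provided $m_0$ is a large constant and $r_1$ is small. Repeat Step 1 with this function in place of $\mathbf 1_A$, with $g=1$ and with $m=n'+m_0$. This is allowed because Proposition \ref{prop:decouple} is uniform over test functions. We obtain (3).

\emph{Step 4: symmetries.} The law of $V$ is even by construction. We have $\cN(V_r(\rho\,\cdot))=V_{\rho r}$, which gives invariance under dilations. Applying $R\in O(d)$ to a solution gives a solution for a noise with the same law and another non-degenerate datum. So isotropy follows from (1).

For translations take $\theta_0(x)=x_1$, for which the increments of $\theta_t$ are stationary in space. Then $\cN(V_r(y_0+\cdot))$ has the law of $V_r$, up to an event of vanishing probability. To pass to the limit we need $\la\eps[V],\chi(\cdot-y_0)\ra>0$ almost surely. This variable is the limit in law of $\eps_r(x+ry_0)/\eps_r(x)$. By stationarity the reciprocal of that ratio has the law of $\eps_r(x-ry_0)/\eps_r(x)$, which is tight by (1). So the limit is positive, and (4) is proved.
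\end{proof}

\appendix
\section{Complements to Section \ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:nash}]
Times $t>1$ follow from $t=1$ by the Chapman--Kolmogorov equation. For $t\le1$ the bounds are invariant under rescaling, so we may take $r=1$. By lower semicontinuity it suffices to treat the diffusive approximation of \cite{DGP25}, uniformly in its parameter $\kappa\in(0,1/2)$.

For that approximation, the mean self-correlation of the solution with datum $\nu$ is $e^{t\mathsf L}(\nu*\nu(-\,\cdot))$, where $\mathsf L=\nabla\cdot((1-\kappa)Q_1+\kappa C(0))\nabla$. The Nash estimate of \cite[Section 6.3]{DGP25} reads $\|e^{t\mathsf L}\|_{L^2\to L^\infty}\lesssim t^{-d/(2\zeta)}$. Let $F_t=e^{t\mathsf L}\delta_0$, a radial function. Since $\mathsf L$ is self-adjoint and non-positive, splitting the time into three equal parts gives
\[
\|F_t\|_\infty\lesssim t^{-d/\zeta},\qquad\|\partial_tF_t\|_\infty\lesssim t^{-1-d/\zeta}.
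\]
The first of these is the first claim. Both terms in the second claim equal $2(F_t(0)-F_t(y))$, which settles the case $|y|\ge1$. For $\rho\le1$, integrate $\partial_tF=\mathsf LF$ over $B_\rho$ and use \eqref{Q}. This gives $\rho^{2\alpha}|\partial_\rho F_t|\lesssim\rho\|\partial_tF_t\|_\infty$. Now integrate in $\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernels}]
In Steps 1 and 2 we assume $r>0$.

\emph{Step 1: weights.} By \eqref{Q}, $|Q_r:D^2w^p|\lesssim w^p$. So \eqref{weak} and Gronwall's lemma give the first bound in \eqref{moment}. The second follows from $(\nu K)^2\le\nu^2K$.

For \eqref{weighted} let $\mu=K^r_{0,t/2}(x,\cdot)$, $q=2p+1$ and $M\ge1$. Apply \eqref{moment} to $\mu\mathbf 1_{w\le M}$, and Lemma \ref{lem:nash} to $\mu\mathbf 1_{w>M}$, whose mass is at most one. This gives
\[
\EE\int_{w\ge M^2}K^r_{0,t}(x,y)^2\dd y\lesssim M^{-2q}\,\EE\int_{w\le M}\mu^2w^q+\EE\int_{w>M}\mu\lesssim M^{-q}w(x)^q .
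\]
Multiply by $M^{2p}$ and sum over dyadic $M$.

\emph{Step 2: stability in $\dot H^{-1}$.} Let $E',E''\lesssim E_0$ be bounded non-negative radial spectra, and put $\delta^2=\int(1\wedge|k|^2)|E'-E''|\dd k$. Let $\nu'_t,\nu''_t$ be the corresponding solutions in the moving frame, built from the same $\xi$ and the same $\nu\in C_c^\infty$. Their coefficients satisfy
\[
\sum_j|v_j'-v_j''|^2+|Q'-Q''|\lesssim\delta^2(1+|y|^2).
\]
The difference $D=\nu'-\nu''$ solves \eqref{weak} for $E'$, with additional terms involving $(v_j'-v_j'')\nu''$ and $(Q'-Q'')\nu''$. Apply It\^o's formula to $|\hat D(k)|^2$ and integrate against $|k|^{-2}$. The terms quadratic in $D$ give
\[
\int|\hat D(k)|^2\int E'(l)\,|P_l^\perp k|^2\big(|k+l|^{-2}-|k|^{-2}\big)\dd l\dd k .
\]
This is non-positive. Indeed, the factor $|P_l^\perp k|^2$ turns the angular average in $l$ into a spherical mean in $\R^{d+2}$, where $|\cdot|^{-2}$ is superharmonic. Such monotonicity of negative Sobolev norms is known from \cite{CZDG24,GGM26}. By Cauchy--Schwarz and Plancherel, the other terms are at most $C\delta(\|\nu_t'\|^2_{L^2(w)}+\|\nu_t''\|^2_{L^2(w)})$. Hence
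\begin{equation}\label{Hm1}
\EE\|\nu'_t-\nu''_t\|^2_{\dot H^{-1}}\lesssim\delta\|\nu\|_{L^2(w)}^2 .
\end{equation}

\emph{Step 3: the limit $r\to0$.} Let $0<r'<r\le1$, so that $\delta\lesssim r^{\sigma/2}$ for the pair $E_r,E_{r'}$. Mollify the kernels at scale $\eta\le1$ in both variables. Lemma \ref{lem:nash}, whose bounds are unchanged by the shift of frame, controls the error. With \eqref{Hm1} we get
\[
\EE\|K^r_{0,t}(x,\cdot)-K^{r'}_{0,t}(x,\cdot)\|_2^2\lesssim(\eta^\zeta+r^{\sigma/2}\eta^{-d-2})\,w(x).
\]
Optimize in $\eta$, and use Cauchy--Schwarz together with \eqref{weighted} for $p=2$. This proves \eqref{stab} with $r'$ in place of $0$. We define $K^0$ as the limit. All the stated properties except the last pass to this limit.

\emph{Step 4: transposition.} For the spectrum $E_r\mathbf 1_{|k|\le N}$, the noise $\sum_jv_jB^j$ is smooth and generates a flow of volume-preserving diffeomorphisms. The inverse of the time-$t$ map is generated by the time-reversed noise \cite[Chapter 4]{Ku90}, which has the same law. So the solution operator has the same law as its adjoint. Let $N\to\infty$ using \eqref{Hm1}, and then let $r\to0$.
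\end{proof}

\end{document}
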